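\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathcal T}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Bubbling along arbitrary times]{Bubbling along arbitrary times for the harmonic map heat flow: general targets, necks and rates}
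\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the harmonic map heat flow from the plane or a closed surface into a closed manifold $N$. For every $N$, any sequence of times approaching the maximal time $T_+$ has a subsequence along which the solution splits into a body map and bubbles, with no loss of energy. If $N$ is homogeneous or two-dimensional, the convergence is uniform and the body map at a finite-time singularity is continuous. This proves Topping's conjecture for these targets. If $N$ is two-dimensional, then for every $\alpha<1$ the finite-time bubbles have size $O((T_+-t)^\alpha)$ and the body map is $C^\alpha$. Finally, we construct a global solution $\R^2\to\Sp^2$ whose bubble depends on the sequence of times, even modulo all symmetries.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}

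Let $\Sigma$ be the Euclidean plane or a closed Riemannian surface, and let $N\subset\R^d$ be a smooth, closed, connected submanifold. The harmonic map heat flow (HMHF) is the negative $L^2$ gradient flow of the energy
\[
E(u)=\int_\Sigma e(u),\qquad e(u)=\tfrac12|\na u|^2 .
\]
With $A$ denoting the second fundamental form of $N$, suitably signed, it reads
\begin{equation}\label{eq:hmhf}
\p_tu=\Delta_\Sigma u+A(u)(\na u,\na u),\qquad u(0)=u_0 .
\end{equation}
For $u_0:\Sigma\to N$ of finite energy, Struwe \cite{St85} constructed a unique solution, smooth on a maximal interval $(0,T_+)$, with
\begin{equation}\label{eq:diss}
E(u(t))+\int_0^t\|\p_tu\|_{L^2}^2\,ds=E(u_0).
\end{equation}
If $T_+<\infty$, energy concentrates at finitely many points $x^\ell$. Away from these points $u(t)$ converges to a finite energy map $u^*$, the \emph{body map}.

A \emph{bubble} is a non-constant harmonic map $\om:\R^2\to N$ of finite energy. It extends smoothly to the sphere \cite{SU}, so $\om(\infty)$ is defined. If times $t_n\to T_+$ are selected so that $\p_tu(t_n)$ is small, then $u(t_n)$ decomposes into bubbles; see \cite{St85,Q,DT,Wa,QT,LW,To-wind}. For maps $\R^2\to\Sp^2$, Jendrej, Lawrie and Schlag \cite{JLS} proved that no selection is needed for a decomposition in the energy norm. Their argument uses that the energies of bubbles are multiples of $4\pi$. They left aside other targets and uniform convergence in the necks, and they asked whether the bubbles depend on the sequence of times. We treat these three points, and we sharpen their bound on the size of the bubbles.

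\subsection{Statement of the results}

When $\Sigma$ is closed, the bubbles forming at a point are written in a fixed isothermal chart centered there. Their terms in \eqref{eq:rem} are multiplied by a fixed cutoff equal to $1$ near that point, and \eqref{eq:orth} refers only to bubbles at the same point.

\begin{mainthm}[Bubbling for every target]\label{thm:1}
Let $u$ solve \eqref{eq:hmhf} with finite energy data, and let $t_n\to T_+$ be any sequence. After passing to a subsequence, there are a map $\om_0$, bubbles $\om_1,\dots,\om_M$ with $M\ge0$, centers $a_{j,n}$ and scales $\lam_{j,n}$ such that
\begin{gather}
\frac{\lam_{j,n}}{\lam_{k,n}}+\frac{\lam_{k,n}}{\lam_{j,n}}+\frac{|a_{j,n}-a_{k,n}|}{\lam_{j,n}}\to\infty\qquad(j\ne k),\label{eq:orth}\\
u(t_n,a_{j,n}+\lam_{j,n}\,\cdot)\to\om_j\quad\text{in $C^\infty_\loc$ off a finite subset of $\R^2$},\label{eq:loc}
\end{gather}
and such that $E(\mathcal R_n)\to0$, where
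\begin{equation}\label{eq:rem}
\mathcal R_n:=u(t_n)-\om_0-\sum_{j=1}^M\Big(\om_j\Big(\frac{\cdot-a_{j,n}}{\lam_{j,n}}\Big)-\om_j(\infty)\Big).
\end{equation}
Moreover:
\begin{enumerate}
\item[(a)] If $T_+<\infty$, then $\om_0=u^*$, and for each $j$ there is $\ell$ with $|a_{j,n}-x^\ell|+\lam_{j,n}\ll\sqrt{T_+-t_n}$.
\item[(b)] If $T_+=\infty$ and $\Sigma=\R^2$, then $\om_0$ is constant and $|a_{j,n}|+\lam_{j,n}\ll\sqrt{t_n}$.
\item[(c)] If $T_+=\infty$ and $\Sigma$ is closed, then $\om_0$ is harmonic, the $a_{j,n}$ converge and $\lam_{j,n}\to0$.
\end{enumerate}
\end{mainthm}

\begin{rem}
For $\Sigma=\R^2$ and $N=\Sp^2$ this is essentially \cite[Theorem 1]{JLS}. For general $N$, it is known that bubbles can be extracted along any sequence of times by parabolic regularity; see the discussion in \cite{RWW}. The content of Theorem \ref{thm:1} is that they account for all of the energy. We know of proofs of this only under additional hypotheses, as in \cite{JLS,SW,W25}.
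\end{rem}

We call $N$ \emph{homogeneous} if its isometry group acts transitively. Examples are the round spheres of all dimensions, the compact symmetric spaces, and compact Lie groups with left-invariant metrics.

\begin{mainthm}[Absence of necks]\label{thm:2}
Suppose that $N$ is homogeneous or that $\dim N=2$. If $T_+<\infty$, then $u^*$ is continuous. In cases \textup{(a)} and \textup{(c)} of Theorem \ref{thm:1} we have $\|\mathcal R_n\|_{L^\infty(\Sigma)}\to0$. In case \textup{(b)} we have $\|\mathcal R_n\|_{L^\infty(D(0,R\sqrt{t_n}))}\to0$ for every $R$, and $\|\mathcal R_n\|_{L^\infty(\R^2)}\to0$ if $u_0$ has a limit at infinity.
\end{mainthm}

\begin{rem}
Some hypothesis on $N$ is necessary, since Topping \cite{To-wind} found a smooth target for which $u^*$ is discontinuous. He conjectured that this cannot happen if $N$ is real-analytic. Continuity of $u^*$ and the absence of necks at finite time were proved by Waldron \cite{W25} for the round $\Sp^2$, and by Song and Waldron \cite{SW} for almost holomorphic flows into K\"ahler manifolds of nonnegative holomorphic bisectional curvature. Rupflin, Waldron and Woodward \cite{RWW} treat analytic targets at points where only one bubble forms. Theorem \ref{thm:2} allows arbitrary bubble trees, and a two-dimensional target may carry any smooth metric.
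\end{rem}

\begin{mainthm}[Rate of blow-up]\label{thm:3}
Suppose that $\dim N=2$ and $T_+<\infty$, and let $\alpha\in(0,1)$. Then $u^*\in C^\alpha(\Sigma)$, and for each $\ell$, as $t\to T_+$,
\begin{equation}\label{eq:moment}
\int_{D(x^\ell,\sqrt{T_+-t})}|x-x^\ell|^2|\na u(t,x)|^2\,dx\les(T_+-t)^{2\alpha}.
\end{equation}
In particular, in Theorem \ref{thm:1}\textup{(a)} we have $|a_{j,n}-x^\ell|+\lam_{j,n}\les(T_+-t_n)^\alpha$.
\end{mainthm}

\begin{rem}
The threshold $1$ for the exponent of the rate is optimal: the solutions of Rapha\"el and Schweyer \cite{RS} have $\lam(t)\simeq(T_+-t)|\log(T_+-t)|^{-2}$. Theorem \ref{thm:3} is new already for the round $\Sp^2$. There Waldron \cite{W25} proved a weighted \L ojasiewicz inequality with every exponent below $2$, which gives a logarithmic modulus of continuity, and he showed that the exponent $2$ would give some H\"older exponent. We obtain the exponent $2$ in \eqref{eq:loj}. For almost holomorphic flows, bounds slightly stronger than ours are due to Song and Waldron \cite{SW} and He, Li and Song \cite{HLS}.
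\end{rem}

The last result answers negatively, for global solutions, the question in \cite{JLS} of whether $u(t)$ is described by fixed bubbles modulated by the symmetries.

\begin{mainthm}[Non-uniqueness of the bubble]\label{thm:4}
Let $\Sigma=\R^2$ and let $N=\Sp^2$ be round. There is a smooth $u_0$ of finite energy, with a limit at infinity, such that $T_+=\infty$ and the following holds. For two sequences $t_n^\pm\to\infty$ and two bubbles $\om^\pm$ of degree four,
\[
E(u(t_n^\pm)-\om^\pm)\to0,
\]
and $\om^+\ne O\circ\om^-\circ\phi$ for every $O\in O(3)$ and every conformal diffeomorphism $\phi$ of $\R^2\cup\{\infty\}$.
\end{mainthm}

\begin{rem}
For equivariant maps into $\Sp^2$ the bubbles are unique \cite{JL}, and for certain non-analytic targets they are not \cite{To-wind}. Our example adapts a mechanism of Gustafson, Nakanishi and Tsai \cite{GNT}, in which a slowly decaying tail makes the \emph{scale} of an equivariant bubble oscillate forever. Here the tail changes its shape.
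\end{rem}

\begin{rem}
We do not prove Topping's conjecture for all analytic targets. We also leave open the endpoint $\alpha=1$ in Theorem \ref{thm:3}, the extension of that theorem to homogeneous targets of higher dimension, and the uniqueness of finite-time bubbles for $N=\Sp^2$.
\end{rem}

\subsection{Summary of the proof}

Consider a neck of $u(t_n)$, that is, a long annulus whose dyadic pieces have vanishing energy. For $\rho$ in the neck, the energy in $D(0,\rho)$ is almost constant over times of order $\rho^2$. At one of these times the classical energy identity applies, so this energy tends to a sum of energies of bubbles. By Sard's theorem such sums form a null set. A neck carrying energy would produce a whole interval of them, and Theorem \ref{thm:1} follows.

For Theorem \ref{thm:2} we follow the Gaussian average $\bar u$ of the solution in self-similar variables. Its speed is at most the weighted tension $\delta$, while Struwe's monotonicity formula \cite{St88} controls the integral of $\delta^2$. We show that the speed is in fact $O(\delta^2)$. For homogeneous targets this comes from the conservation laws given by Killing fields, as in H\'elein's work \cite{He}. For surfaces we use divergence-free fields, together with an estimate for the Hopf differential in the spirit of \cite{To-rep}. In both cases Waldron's inequality \cite[Lemma 2.1]{W25} is essential.

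For a surface target, the number of preimages of a point is an integer-valued function with a small distributional gradient. A form of Allard's constancy lemma \cite{Al} turns this into the optimal \L ojasiewicz inequality. A blow-up argument and a virial identity then give Theorem \ref{thm:3}. Theorem \ref{thm:4} is proved by modulation analysis.

\subsection{Notational conventions}

We write $D(y,r)$ for discs, $D_r=D(0,r)$, and $E(u;U)=\int_Ue(u)$. The notation $a\les b$ means $a\le Cb$, and $a_n\ll b_n$ means $a_n/b_n\to0$. We fix $\chi\in C_c^\infty(D_2)$ with $0\le\chi\le1$ and $\chi=1$ on $D_1$. We set $\jz=(1+|z|^2)^{1/2}$, and $|N|$ is the area of a surface $N$.

\section{Preliminaries}

\subsection{Properties of harmonic maps}

By \cite{SU} there is $\eps_0=\eps_0(N)>0$ such that every bubble has energy at least $\eps_0$. Let $\Lambda\subset[0,\infty)$ be the set of finite sums of energies of harmonic maps $\Sp^2\to N$.

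\begin{lem}\label{lem:sard}
The set $\Lambda$ has Lebesgue measure zero.
\end{lem}

\begin{proof}
A sum of $k$ energies is the energy of a harmonic map into $N^k$. So it suffices to show, for any closed $N$, that the energies of harmonic maps $\Sp^2\to N$ form a null set. We use the Lyapunov--Schmidt reduction, as in \cite{Si}.

Write the maps near a harmonic map $\om$ as $\exp_\om V$, with $V$ a $C^{2,1/2}$ section of $\om^*TN$. The $L^2$ gradient $\mathcal M$ of $V\mapsto E(\exp_\om V)$ is smooth from $C^{2,1/2}$ to $C^{0,1/2}$. Its derivative at $0$ is self-adjoint and elliptic. Let $\Pi$ be the orthogonal projection onto the range of this derivative. By the implicit function theorem, $\{\Pi\mathcal M(V)=0\}$ is a smooth finite-dimensional manifold near $0$. All harmonic maps near $\om$ lie on it and are critical points of the restriction of $E$. By Sard's theorem their energies form a null set. Since $C^\infty(\Sp^2;N)$ is separable, countably many such neighborhoods cover all harmonic maps.
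\end{proof}

\subsection{Properties of the harmonic map heat flow}

In an isothermal chart with metric $h|dx|^2$, the flow is
\begin{equation}\label{eq:flow}
h\,\p_tu=\T(u):=\Delta u+A(u)(\na u,\na u),
\end{equation}
with Euclidean derivatives. Let $S_{ij}(u)=\p_iu\cdot\p_ju-e(u)\delta_{ij}$ be the stress tensor, which is trace-free. For a cutoff $\psi$, integration by parts gives
\begin{gather}
\frac{d}{dt}\int\psi\,e(u)=-\int\psi h|\p_tu|^2-\int\p_tu\cdot(\na\psi\cdot\na u),\label{eq:le}\\
\int\T(u)\cdot(\na\psi\cdot\na u)=-\int\p_i\p_j\psi\,S_{ij}(u).\label{eq:stress}
\end{gather}
Suppose $0\le\psi\le1$ and $E(u(t))\le E_0$, and put $\mathcal D=\int_{t_1}^{t_2}\int|\p_tu|^2$. Then \eqref{eq:le} gives
\begin{equation}\label{eq:le2}
\Big|\int\psi\,e(u(t_2))-\int\psi\,e(u(t_1))\Big|\les\mathcal D+\|\na\psi\|_{L^\infty}\sqrt{(t_2-t_1)E_0\mathcal D}.
\end{equation}

We use the following standard facts, after decreasing $\eps_0(N)$; see \cite{St85} and \cite[Theorem 3.4]{SW}, and \cite[Section 2.2]{JLS} for the plane.

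\begin{thm}\label{thm:struwe}
\textup{(i) ($\eps$-regularity)} Let $u$ solve \eqref{eq:flow} on $[-r^2,0]\times D_r$ with $\sup_tE(u(t);D_r)\le\eps<\eps_0$. Then $|\na^ku|\le C_k\sqrt\eps\,r^{-k}$ on $[-r^2/4,0]\times D_{r/2}$ for $k\ge1$. The constants depend on $N$ and on bounds for $\log h(r\,\cdot)$ and its derivatives.

\textup{(ii)} The solution of \eqref{eq:hmhf} has $\na^2u\in L^2((0,T)\times\Sigma)$ for $T<T_+$. If $T_+<\infty$, there is a finite nonempty set of points $x^\ell$ with $\limsup_{t\to T_+}E(u(t);D(x^\ell,r))\ge\eps_0$ for all $r>0$. Outside any neighborhood of this set, $u(t)\to u^*$ in $\dot H^1$ and in every $C^k$.
\end{thm}

On the plane, the convergence near infinity in (ii) follows from \eqref{eq:le2} and (i). The next lemma is also known \cite{To-wind,JLS}.

\begin{lem}[No self-similar concentration]\label{lem:ss}
\textup{(a)} Let $T_+<\infty$, $K>1$, and take $x^\ell=0$. As $\rho\to0$,
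\[
\sup\big\{E(u(t);D_{K\rho}\setminus D_{\rho/K}):T_+-K\rho^2\le t<T_+\big\}\to0 .
\]
Hence $|x||\na u|+|x|^2|\p_tu|\to0$ as $x\to0$, uniformly in each region $|x|\ge c\sqrt{T_+-t}$ with $c>0$.

\textup{(b)} Let $T_+=\infty$, $\Sigma=\R^2$ and $c>0$. Then $E(u(t);\R^2\setminus D_{c\sqrt t})\to0$ as $t\to\infty$. Hence $\sqrt t\sup_{|x|\ge c\sqrt t}|\na u(t)|\to0$.
\end{lem}

\begin{proof}
For (a), apply \eqref{eq:le2} between $t$ and $T_+$ with a cutoff adapted to the annulus, and use \eqref{eq:diss} and $E(u^*)<\infty$. For (b), apply it between a large fixed time and $t$, with $\psi=1-\chi(2x/(c\sqrt t))$. The pointwise statements follow from $\eps$-regularity.
\end{proof}

\subsection{Localized sequential bubbling}

We need only the following part of the classical theory.

\begin{thm}[Energy identity \cite{Q,DT,Wa,LW}]\label{thm:ei}
Let $v_n:D_1\to N$ be smooth maps of bounded energy with $\|\T(v_n)\|_{L^2}\to0$. If $v_n\to v$ in $L^2$ and $e(v_n)\,dx\rightharpoonup e(v)\,dx+m\boldsymbol\delta_0$, then $m\in\Lambda$.
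\end{thm}

\begin{defn}
Let $\Omega$ be a disc or the plane, and suppose each compact subset of $\Omega$ lies in $\Omega_n$ for large $n$. Smooth solutions $u_n$ of $h_n\p_tu_n=\T(u_n)$ on $[-1,0]\times\Omega_n$ are \emph{asymptotically static} in $\Omega$ if $h_n\to h>0$ in $C^\infty_\loc(\Omega)$ and
\[
\sup_{n,t}E(u_n(t);\Omega_n)<\infty,\qquad\int_{-1}^0\int_{\Omega_n}|\p_tu_n|^2\to0 .
\]
\end{defn}

If $a_n\to a\in\Omega$ and $\lam_n\to0$, then $u_n(\lam_n^2t,a_n+\lam_nx)$ is asymptotically static in $\R^2$. We call it the \emph{blow-up at} $(a_n,\lam_n)$.

\begin{lem}[Compactness]\label{lem:comp}
Let $u_n$ be asymptotically static in $\Omega$. After passing to a subsequence, there are a harmonic map $\om:\Omega\to N$, a finite set $\mathcal S\subset\Omega$ and masses $m_x\in\Lambda\cap[\eps_0,\infty)$ such that $u_n\to\om$ in $C^\infty_\loc([-\frac12,0]\times(\Omega\setminus\mathcal S))$. Moreover, for every sequence $s_n\in[-1,0]$,
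\[
u_n(s_n)\to\om\ \text{ in }L^2_\loc(\Omega),\qquad e(u_n(s_n))\,dx\rightharpoonup e(\om)\,dx+\sum_{x\in\mathcal S}m_x\boldsymbol\delta_x .
\]
\end{lem}

\begin{proof}
Pass to a subsequence along which $e(u_n(0))\,dx$ converges. By \eqref{eq:le2}, $e(u_n(s_n))\,dx$ has the same limit for all $s_n$. Also $\|u_n(s_n)-u_n(0)\|_{L^2}\to0$. Let $\mathcal S$ be the set of atoms of mass at least $\eps_0$. Off $\mathcal S$, $\eps$-regularity gives smooth subconvergence. The limit is independent of $t$, so it is harmonic, and its singularities are removable \cite{SU}. Finally choose $s_n$ with $\|\p_tu_n(s_n)\|_{L^2}\to0$ and apply Theorem \ref{thm:ei} near each point of $\mathcal S$.
\end{proof}

\subsection{Two real-variable lemmas}

\begin{lem}\label{lem:poinc}
Let $f\in C_c^\infty(\R^2)$ and let $c$ be its mean over $D_4\setminus D_3$. Then
\[
\int_{D_4}|f-c|^2\les\int_{D_4}|y|^2|\na f|^2,\qquad\int_{\R^2}|f-c|^2e^{-|y|^2/4}\les\int_{\R^2}|y|^2|\na f|^2e^{-|y|^2/4}.
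\]
\end{lem}

\begin{proof}
Take $\zeta\in C_c^\infty(D_4)$ with $\zeta=1$ on $D_3$. Then $\dv(\zeta y)=2$ on $D_3$, and $-\dv((1-\zeta)ye^{-|y|^2/4})\ge e^{-|y|^2/4}$ outside $D_4$. Multiply each divergence by $|f-c|^2$, integrate by parts and use Cauchy--Schwarz. On $D_4\setminus D_3$ use the usual Poincar\'e inequality.
\end{proof}

The next lemma is a variant of the strong constancy lemma of \cite{Al}.

\begin{lem}\label{lem:const}
Let $Q$ be an open square and let $\eta\in C_c^\infty(Q)$ have integral $1$. Suppose $\nu\in L^1(Q)$ is integer-valued and $|\int\nu\dv X|\le\beta\|X\|_{C^1}$ for all $X\in C_c^\infty(Q;\R^2)$. Then $\dist(\int\nu\eta,\Z)\le C(Q,\eta)\beta$.
\end{lem}

\begin{proof}
Put $c=\int\nu\eta$. For $f\in C_c^\infty(Q)$, integrating in one variable at a time gives $f-\eta\int f=\dv X$, with $X\in C_c^\infty(Q)$ and $\|X\|_{C^1}\les\|f\|_{C^1}$. Hence $|\int(\nu-c)f|\les\beta\|f\|_{C^1}$.

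Fix $\zeta\in C_c^\infty(Q)$ equal to $1$ on a smaller square $Q'$, and let $g=\zeta(\nu-c)$. Since $\zeta\dv X=\dv(\zeta X)-\na\zeta\cdot X$, we have $|\int g\dv X|\les\beta\|X\|_{C^1(\overline Q)}$ for all smooth $X$. By the Hahn--Banach and Riesz theorems, $\p_ig=\p_jM_{ij}+M_i$ for measures on $\overline Q$ of total mass $O(\beta)$. Thus
\[
g=\p_i\p_j\Delta^{-1}M_{ij}+\p_i\Delta^{-1}M_i .
\]
The operators $\p_i\p_j\Delta^{-1}$ are of weak type $(1,1)$, and the kernel of $\p_i\Delta^{-1}$ is locally integrable. Mollifying and passing to the limit, we get $|Q'\cap\{|g|>s\}|\les\beta/s$ for all $s>0$. But $|g|\ge\dist(c,\Z)$ a.e.\ on $Q'$.
\end{proof}

\section{Proofs of the main results}

\subsection{Weighted estimates}\label{ssec:weighted}

Here $u$ is a smooth solution of \eqref{eq:flow} on $[-1,0)\times D_2$ with $h(0)=1$, $\sup_tE(u(t))\le E_0$ and $\iint|\p_tu|^2\le E_0$. Constants depend only on $N$, $E_0$ and bounds for $h$, $1/h$ and $\na h$. For $\tau=-t\in(0,\frac1{64}]$ set
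\[
G=e^{-|x|^2/4\tau},\qquad d\mu=\chi G\,dx,\qquad W=\T(u)-\frac{x\cdot\na u}{2\tau}.
\]
Then $GW$ is the tangential part of $\dv(G\na u)$. With $u=u(-\tau)$ and $R\in[4,\infty]$, define
\begin{gather*}
\Phi(\tau)=\int e(u)\,d\mu,\qquad\bar u(\tau)=\frac1{4\pi\tau}\int u\,d\mu,\\
\delta(\tau)^2=\tau\int|W|^2d\mu+\tau^2,\qquad\sigma_R(\tau)^2=\frac1\tau\int_{|x|\le R\sqrt\tau}|x|^2|\na u|^2d\mu+\tau^2,
\end{gather*}
and write $\sigma=\sigma_\infty$. Terms in which a derivative falls on $\chi$ are exponentially small in $1/\tau$, and the summands $\tau^2$ serve to absorb them. Let $v(y)=u(-\tau,\sqrt\tau y)$.

The first two estimates below are local forms of \cite[Lemma 2.1]{W25} and of Struwe's monotonicity formula \cite{St88}.

\begin{lem}\label{lem:w}
For every target $N$ and $0<\tau_1<\tau_2\le\frac1{64}$,
\begin{gather}
\sigma^2+\tau\int\big(|\T(u)|^2+|\p_tu|^2\big)d\mu\les\delta^2,\label{eq:poh}\\
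\int_{\tau_1}^{\tau_2}\delta^2\,\frac{d\tau}\tau\le2\big(\Phi(\tau_2)-\Phi(\tau_1)\big)+C\tau_2 .\label{eq:mono}
\end{gather}
Moreover, there is $p=p(\tau)\in N$ such that
\begin{equation}\label{eq:p}
\|v-p\|_{L^2(D_4)}\les\sigma_4,\qquad\frac1\tau\int|u-p|^2d\mu+|\bar u-p|^2\les\sigma^2 .
\end{equation}
\end{lem}

\begin{proof}
Multiply $\dv(G\na u)$ by $\chi\,x\cdot\na u$ and integrate by parts twice. This gives
\begin{equation}\label{eq:poh0}
\int W\cdot(x\cdot\na u)\,d\mu=-\frac1{4\tau}\int|x|^2|\na u|^2d\mu+O(\tau^{10}).
\end{equation}
Hence $\sigma^2\les\delta\sigma$, and \eqref{eq:poh} follows. Next, $\p_tG=-|x|^2G/4\tau^2$, so \eqref{eq:poh0} yields
\[
\Phi'(\tau)=\int\Big(\p_tu-\frac{x\cdot\na u}{2\tau}\Big)\cdot W\,d\mu+O\big(\tau^8(1+\|\p_tu\|_{L^2})\big).
\]
The expression in parentheses under the integral is $W+(1-h)\p_tu$, and $|1-h|^2G\les\tau$. Therefore $\delta^2/\tau\le2\Phi'+C\tau(1+\|\p_tu\|_{L^2}^2)$, which gives \eqref{eq:mono}.

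For \eqref{eq:p}, apply Lemma \ref{lem:poinc} to $\chi(2\sqrt\tau y)v(y)$. Take for $p$ a point of $N$ nearest to $c$, so that $|u-p|\le2|u-c|$.
\end{proof}

Now let $\dim N=2$. For a vector field $X$ on $N$, let $\na^0X$ be the trace-free part of its covariant derivative. If $s_1\ge s_2$ are the singular values of $dv$, then $S(v)$ and the trace-free part of $\sum_i\p_iv\otimes\p_iv$ both have eigenvalues $\pm\frac12(s_1^2-s_2^2)$. Thus, with $Jv=s_1s_2$,
\begin{equation}\label{eq:alg}
\sum_i\langle\na_{\p_iv}X,\p_iv\rangle=e(v)(\dv X)(v)+O\big(|\na^0X(v)||S(v)|\big),\qquad0\le e(v)-Jv\les|S(v)|.
\end{equation}
Given $p\in N$, $\xi\in T_pN$ and a trace-free endomorphism $B$ of $T_pN$, there is a vector field $X_{\xi,B}$ with
\begin{equation}\label{eq:ham}
\dv X_{\xi,B}=0,\quad X_{\xi,B}(p)=\xi,\quad\na X_{\xi,B}(p)=B,\quad\|X_{\xi,B}\|_{C^2}\les|\xi|+|B| .
\end{equation}
Indeed, take the rotated gradient of a quadratic polynomial in normal coordinates, cut off near $p$.

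\begin{lem}\label{lem:surf}
Let $\dim N=2$, and let $v:D_4\to N$ be any smooth map with $E(v)\le E_0$. Suppose that $p\in N$ and that the numbers $0<\sigma\le\delta$ satisfy
\[
\|v-p\|_{L^2}+\||y|\na v\|_{L^2}\le\sigma,\qquad\|\T(v)\|_{L^2}\le\delta .
\]
Then
\[
\int_{D_2}|v-p||S(v)|\les\delta\sigma,\qquad\dist\big(E(v;D_1),|N|\Z\big)\les\delta\sigma .
\]
\end{lem}

\begin{proof}
We may assume $\sigma\le1$. Write $z=y_1+iy_2$ and $\Psi=\p_zv\cdot\p_zv$. Then $|\Psi|\simeq|S(v)|$ and $\p_{\bar z}\Psi=\frac12\T(v)\cdot\p_zv$. With $\zeta$ as in the proof of Lemma \ref{lem:poinc}, the function $f=\p_{\bar z}(\zeta\Psi)$ satisfies $\|f\|_{L^1}\les\delta$ and $\|zf\|_{L^1}\les\delta\sigma$. The compactly supported functions $\zeta\Psi$ and $z\zeta\Psi$ are the convolutions of $1/(\pi z)$ with $f$ and $zf$. So Minkowski's inequality gives
\[
\|(\sigma+|z|)\zeta\Psi\|_{L^{3/2}(D_r)}\les\delta\sigma r^{1/3}\qquad(r>0).
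\]
Since $v$ is bounded, $\|v-p\|_{L^3}\les\sigma^{2/3}$. Split $D_2$ into $D_\sigma$ and dyadic annuli of radii $r=2^k\sigma$. By H\"older's inequality,
\[
\int_{D_2}|v-p||\Psi|\les\delta\sigma\sum_{k\ge0}2^{-2k/3}\les\delta\sigma .
\]

For the second claim, let $X$ be a vector field with $|X(q)|+|\na^0X(q)|\le K|q-p|$ on $N$. Multiply $\T(v)$ by $\chi X(v)$ and integrate by parts. By \eqref{eq:alg} and the first claim,
\begin{equation}\label{eq:var}
\Big|\int\chi\,e(v)(\dv X)(v)\Big|\les K\int_{D_2}|v-p|\big(|S(v)|+|\T(v)|+|\na\chi||\na v|\big)\les K\delta\sigma .
\end{equation}

Fix two squares with disjoint closures in area-preserving charts of $N$. One of them, $Q$, is at distance $\gtrsim1$ from $p$. Let $\nu(q)=\#\{y\in D_1:v(y)=q\}$. If $g$ is bounded and supported in $Q$, then the area formula, \eqref{eq:alg} and the first claim give
\begin{equation}\label{eq:area}
\Big|\int\chi\,e(v)g(v)-\int_Q\nu g\Big|\les\|g\|_{L^\infty}\Big(\int_{D_1}|v-p||S(v)|+\sigma^2\Big)\les\|g\|_{L^\infty}\delta\sigma .
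\end{equation}
By \eqref{eq:var} and \eqref{eq:area}, Lemma \ref{lem:const} applies to $\nu$ with $\beta\les\delta\sigma$. Thus, for a fixed $\eta\in C_c^\infty(Q)$ of integral $1$,
\[
\dist\Big(\int\chi\,e(v)\eta(v),\Z\Big)\les\delta\sigma .
\]
Finally solve $\Delta_Nw=1-|N|\eta$. Let $\xi=\na w(p)$, $B=\na^0\na w(p)$ and $X=\na w-X_{\xi,B}$. Then \eqref{eq:var} applies with $K\les1$, and it gives
\[
\int\chi\,e(v)=|N|\int\chi\,e(v)\eta(v)+O(\delta\sigma).
\]
The left side is $E(v;D_1)+O(\sigma^2)$.
\end{proof}

We return to the solution $u$.

\begin{prop}\label{prop:key}
If $N$ is homogeneous or $\dim N=2$, then
\begin{equation}\label{eq:mean}
|\bar u(\tau_2)-\bar u(\tau_1)|\les\int_{\tau_1}^{\tau_2}\delta^2\,\frac{d\tau}\tau+\sqrt{\tau_2}.
\end{equation}
If $\dim N=2$, then, uniformly in $R\ge4$,
\begin{equation}\label{eq:loj}
\dist\big(\Phi(\tau),|N|\Z\big)\les\delta\sigma_R+R^{-2}\delta^2\les\delta^2 .
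\end{equation}
\end{prop}

\begin{proof}
We have $\p_t(G/\tau)=\dv(xG)/2\tau^2$ and $\|(1-h)G\|_{L^2(D_2)}\les\tau$. Hence
\[
-\bar u'(\tau)=\frac1{4\pi\tau}\int W\,d\mu+O\big(1+\|\p_tu\|_{L^2}\big).
\]
So \eqref{eq:mean} follows once we show $|\int W\,d\mu|\les\delta^2$.

Let $\xi\in\R^d$ be a unit vector, and let $\xi^\top$ be its projection to $T_pN$, with $p$ as in \eqref{eq:p}. Let $X$ be a vector field with $X(p)=\xi^\top$ and $\|X\|_{C^2}\les1$. Since $W\in T_uN$, we have $\xi\cdot W=X(u)\cdot W+O(|u-p||W|)$. By \eqref{eq:p} and an integration by parts,
\[
\xi\cdot\int W\,d\mu=-\int\sum_i\langle\na_{\p_iu}X,\p_iu\rangle\,d\mu+O(\delta\sigma).
\]
If $N$ is homogeneous, we may take $X$ to be a Killing field, and the integrand on the right vanishes. If $\dim N=2$, take $X=X_{\xi^\top,0}$ from \eqref{eq:ham}. By \eqref{eq:alg} the integrand is $O(|u-p||S(u)|)$. By \eqref{eq:poh} and \eqref{eq:p}, Lemma \ref{lem:surf} applies to $v$ with the numbers $C\sigma_4$ and $C'\delta$. So the region $|x|\le2\sqrt\tau$ contributes $O(\delta\sigma)$. Its complement contributes $O(\sigma^2)$. Since $\sigma\les\delta$, this proves \eqref{eq:mean}.

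For \eqref{eq:loj}, split the integral defining $\Phi$ at $|x|=\sqrt\tau$ and $|x|=R\sqrt\tau$. This gives $|\Phi-E(v;D_1)|\les\sigma_R^2+R^{-2}\sigma^2$. Now use Lemma \ref{lem:surf} and \eqref{eq:poh}.
\end{proof}

\subsection{Necks}

\begin{lem}\label{lem:neck}
Let $u_n$ be asymptotically static in $\Omega$. Let $a_n\to a\in\Omega$ and $0<r_n\le R_n\to0$, and put $\mathcal A_n=\{r_n\le|x-a_n|\le R_n\}$. Suppose that for every $K>1$ and every sequence $\rho_n\in[r_n,R_n]$,
\begin{equation}\label{eq:neck}
E\big(u_n(0);D(a_n,K\rho_n)\setminus D(a_n,\rho_n/K)\big)\to0 .
\end{equation}
Then $E(u_n(0);\mathcal A_n)\to0$. If $N$ is homogeneous or $\dim N=2$, then also $\osc_{\mathcal A_n}u_n(0)\to0$.
\end{lem}

\begin{proof}
Translate, and rescale $t$ and $x$ by factors bounded above and below, so that $a_n=0$, $h_n(0)=1$ and $\Omega\supset D_3$. Let $\Phi_n$ and $\bar u_n$ be the quantities of Section \ref{ssec:weighted} for $u_n$.

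Given $\rho_n\in[r_n,R_n]$, apply Lemma \ref{lem:comp} to the blow-up at $(0,\rho_n)$. By \eqref{eq:neck} the limit measure is carried by the origin, so the limit map is a constant $c$. Using the convergence at $t=0$ and at $t=-1$, we find that along a subsequence, for some $m\in\Lambda$,
\begin{equation}\label{eq:lim}
E(u_n(0);D_{\rho_n})\to m,\quad\sup_{|x|=\rho_n}|u_n(0,x)-c|\to0,\quad\Phi_n(\rho_n^2)\to m,\quad\bar u_n(\rho_n^2)\to c .
\end{equation}

Suppose the first claim fails. Then along a subsequence $E(u_n(0);D_{r_n})\to m_-$ and $E(u_n(0);D_{R_n})\to m_+$, with $m_-<m_+$. For any $m\in(m_-,m_+)$ and large $n$ we can choose $\rho_n\in[r_n,R_n]$ with $E(u_n(0);D_{\rho_n})=m$. By \eqref{eq:lim}, $m\in\Lambda$. So $\Lambda$ contains an interval, contrary to Lemma \ref{lem:sard}.

For the second claim, take any points $x_n,x_n'\in\mathcal A_n$ and apply \eqref{eq:lim} to the radii $|x_n|$ and $|x_n'|$. By the first claim the two values of $m$ agree. Then \eqref{eq:mono} and \eqref{eq:mean} show that the two values of $c$ agree. Hence every subsequence has a further subsequence along which $u_n(0,x_n)-u_n(0,x_n')\to0$.
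\end{proof}

The induction in the next proof is the usual bubble tree construction.

\begin{prop}\label{prop:local}
Let $u_n$ be asymptotically static in $\Omega$, with limit $(\om,\mathcal S)$ as in Lemma \ref{lem:comp}. After passing to a subsequence, there are finitely many bubbles $\om_j$, with $\lam_{j,n}\to0$ and $a_{j,n}$ converging to points of $\mathcal S$, such that \eqref{eq:orth} and \eqref{eq:loc} hold for $u_n(0)$ and
\[
u_n(0)-\om-\sum_j\Big(\om_j\Big(\frac{\cdot-a_{j,n}}{\lam_{j,n}}\Big)-\om_j(\infty)\Big)\to0\quad\text{in }\dot H^1_\loc(\Omega).
\]
If $N$ is homogeneous or $\dim N=2$, the convergence also holds in $L^\infty_\loc(\Omega)$.
\end{prop}

\begin{proof}
We use induction on an integer $k$ such that all $m_x\le k\eps_0/2$. If $k=1$, then $\mathcal S$ is empty and there is nothing to prove. The terms attached to one point of $\mathcal S$ tend to zero in $C^1$ away from that point. So in the inductive step we may work in a small disc $D_{r_0}$ whose closure meets $\mathcal S$ only at $0$. Write $m$ for the mass at $0$.

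Choose $R_n\to0$ so slowly that $u_n(0)-\om\to0$ in $C^1(D_{r_0}\setminus D_{R_n^2})$. Then the energies of $u_n(0)$ in $D_{R_n^2}$ and in $D_{\sqrt{R_n}}$ both tend to $m$. Let $D(a_n,\lam_n)$ have the least radius among the discs in $D_{R_n}$ carrying energy $m-\eps_0/2$. For large $n$ we have $\lam_n\le R_n^2$. The disc must meet $D_{R_n^2}$, so $|a_n|\le2R_n^2$.

Let $(\om_1,\mathcal S_1)$ be the limit of the blow-up at $(a_n,\lam_n)$, where $\om_1$ may be constant. By minimality of $\lam_n$, all of its masses are at most $m-\eps_0/2$. The induction hypothesis decomposes the blow-up on compact sets, and hence on $D_{K_n}$ for some $K_n\to\infty$ with $K_n\le1/R_n$. Put $r_n=K_n\lam_n$. In the original variables, let $Q_n$ be the sum of the resulting bubble terms and of $\om_1((\cdot-a_n)/\lam_n)-\om_1(\infty)$. These terms satisfy \eqref{eq:orth} and \eqref{eq:loc}, once we omit $\om_1$ if it is constant. In the norms in question,
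\begin{align*}
u_n(0)-Q_n-\om_1(\infty)&\to0\quad\text{on }D(a_n,r_n),& Q_n&\to0\quad\text{outside }D(a_n,r_n),\\
u_n(0)-\om&\to0\quad\text{on }D_{r_0}\setminus D(a_n,R_n),&\om-\om(0)&\to0\quad\text{on }D(a_n,R_n).
\end{align*}

It remains to treat $\mathcal A_n=\{r_n\le|x-a_n|\le R_n\}$. If $\rho_n\in[r_n,R_n]$, then any limit measure of the blow-up at $(a_n,\rho_n)$ has mass at most $\eps_0/2$ off the origin. So it has no atom there, and the limit harmonic map is constant. Thus \eqref{eq:neck} holds, and Lemma \ref{lem:neck} gives the convergence in energy. When the oscillation on $\mathcal A_n$ vanishes, the values on the two boundary circles show that $\om_1(\infty)=\om(0)$. Uniform convergence follows.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:1} and \ref{thm:2}}

Statements about uniform convergence are made under the hypothesis of Theorem \ref{thm:2}. By \eqref{eq:diss}, each rescaled sequence below is asymptotically static.

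\emph{Case} (c). Apply Lemma \ref{lem:comp} to $u(t_n+\cdot)$ in finitely many isothermal charts covering $\Sigma$. The limits define a harmonic map $\om_0$. Then apply Proposition \ref{prop:local} near each concentration point.

\emph{Case} (b). Consider $u(t_n+\frac12t_nt,\sqrt{t_n/2}\,x)$. By Lemma \ref{lem:ss}(b), its limit is a constant $\om_0$ and $\mathcal S\subset\{0\}$. Proposition \ref{prop:local} gives the decomposition on $D_{R\sqrt{t_n}}$ for every $R$, with $|a_{j,n}|+\lam_{j,n}\ll\sqrt{t_n}$. Outside $D_{\sqrt{t_n}}$, both $u(t_n)$ and the bubble terms have vanishing energy.

Suppose that $u_0\to u_\infty$ at infinity. By \eqref{eq:diss}, $\|u(t)-u_0\|_{L^2}=o(\sqrt t)$. Average over $D(x,\sqrt t/2)$ and use the gradient bound of Lemma \ref{lem:ss}(b). This gives $u(t,x)\to u_\infty$ uniformly for $|x|\ge\sqrt t$. So $\om_0=u_\infty$ and $\mathcal R_n\to0$ uniformly on $\R^2$.

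\emph{Case} (a). We work in a chart with $x^\ell=0$, and first prove that $u^*$ is continuous under the hypothesis of Theorem \ref{thm:2}. Let $0<r_n\le R_n\to0$ be arbitrary. Choose $s_n\to T_+$ so that $u(s_n)-u^*\to0$ in $\dot H^1\cap L^\infty$ outside the discs $D(x^\ell,r_n^2)$. Consider $u(s_n+R_nt,\sqrt{R_n}\,x)$ and the annuli with radii $r_n/\sqrt{R_n}$ and $\sqrt{R_n}$. They satisfy \eqref{eq:neck}, because $E(u^*)<\infty$. By Lemma \ref{lem:neck}, the oscillation of $u^*$ on $\{r_n\le|x|\le R_n\}$ tends to zero. Hence $u^*$ has a limit at $0$.

Now let $N$ and $t_n$ be arbitrary. Choose $\rho_n\to0$ so slowly that $u(t_n)-u^*\to0$ in $\dot H^1\cap L^\infty$ outside the discs $D(x^\ell,\rho_n^2)$. The sequence $u(t_n+\rho_n^2t,\rho_nx)$ has a constant limit $c$, with $\mathcal S\subset\{0\}$. Proposition \ref{prop:local} decomposes $u(t_n)$ on $D_{\rho_n}$, with $c$ in place of $u^*$. The bubble terms vanish in the limit outside $D_{\rho_n}$, and $E(u^*;D_{\rho_n})\to0$. So $E(\mathcal R_n)\to0$. If $u^*$ is continuous, the values on $\p D_{\rho_n}$ show that $c=u^*(0)$, and $\mathcal R_n\to0$ uniformly.

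It remains to locate the bubbles. Put $d_n=|a_{j,n}|+\lam_{j,n}$, so that $d_n\to0$. Any subsequence has a further subsequence along which $-a_{j,n}/\lam_{j,n}$ converges in $\R^2\cup\{\infty\}$. Take a closed disc that avoids this limit and the exceptional set in \eqref{eq:loc}, and on which $\om_j$ has positive energy. For $y$ in this disc, $|a_{j,n}+\lam_{j,n}y|\simeq d_n$. Hence, for some $K$ and large $n$,
\begin{equation}\label{eq:locate}
E\big(u(t_n);D_{Kd_n}\setminus D_{d_n/K}\big)\ge1/K .
\end{equation}
By Lemma \ref{lem:ss}(a), this forces $d_n\ll\sqrt{T_+-t_n}$. \qed

\subsection{Proof of Theorem \ref{thm:3}}

After translating and rescaling, we are in the setting of Section \ref{ssec:weighted}, with the singular point at $(t,x)=(0,0)$. By \eqref{eq:mono}, the limit $\Phi(0+)$ exists and
\[
F(\tau):=\tau+\int_0^\tau\delta(s)^2\,\frac{ds}s\le2\big(\Phi(\tau)-\Phi(0+)\big)+C\tau .
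\]
In particular $\liminf_{\tau\to0}\delta=0$, so $\Phi(0+)\in|N|\Z$ by \eqref{eq:loj}. Therefore there is $\tau_0>0$ such that, for $\tau\le\tau_0$ and uniformly in $R\ge4$,
\begin{equation}\label{eq:F}
F(\tau)\les\delta\sigma_R+R^{-2}\delta^2+\tau .
\end{equation}
Fix $\gamma\in(0,1)$. In Steps 1--3 we prove
\begin{equation}\label{eq:decay}
F(\tau)\les\tau^\gamma .
\end{equation}

\textbf{Step 1: normalization.} Suppose \eqref{eq:decay} fails. Then there are $\tau_n\to0$ at which $F(\tau)\tau^{-\gamma}$ attains its maximum over $[\tau_n,\tau_0]$, and $\kappa_n^2:=F(\tau_n)\gg\tau_n^\gamma$. We have $\kappa_n\to0$ and
\[
F(\tau_n\tau)\le\kappa_n^2\max(1,\tau^\gamma)\qquad(\tau\le\tau_0/\tau_n).
\]
Put $u_n(t,x)=u(\tau_nt,\sqrt{\tau_n}x)$, $h_n=h(\sqrt{\tau_n}\,\cdot)$ and $V_n=(u_n-\bar u(\tau_n))/\kappa_n$. By \eqref{eq:mean},
\begin{equation}\label{eq:means}
|\bar u(\tau_n\tau)-\bar u(\tau_n)|=O(\kappa_n^2+\sqrt{\tau_n})=o(\kappa_n)
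\end{equation}
uniformly for bounded $\tau$. Together with \eqref{eq:poh} and \eqref{eq:p}, this gives, for every $s>0$,
\begin{equation}\label{eq:Vn}
\limsup_{n\to\infty}\int_s^{2s}\!\!\int\Big(\tau|\p_tV_n|^2+\frac{|x|^2|\na V_n|^2+|V_n|^2}\tau\Big)\chi(\sqrt{\tau_n}x)G\,dx\,\frac{d\tau}\tau\les\max(1,s^\gamma).
\end{equation}
So a subsequence converges weakly in $L^2_\loc((-\infty,0)\times\R^2)$ to some $V$, and strongly off the line $x=0$. The limit obeys the weighted $L^2$ bound in \eqref{eq:Vn}. By \eqref{eq:means}, $\int VG\,dx=0$ for a.e.\ $t$. Since
\begin{equation}\label{eq:Veq}
h_n\p_tV_n-\Delta V_n=\kappa_nA(u_n)(\na V_n,\na V_n),
\end{equation}
$V$ solves the heat equation for $x\ne0$.

\textbf{Step 2: the limit vanishes.} Let $\eta_k(x)$ be logarithmic cutoffs, equal to $1$ near $0$, with shrinking supports and $\|\na\eta_k\|_{L^2}+\||x|\na^2\eta_k\|_{L^2}\to0$. If a test function $\varphi$ vanishes on $x=0$, then $(\p_t+\Delta)(\eta_k\varphi)\to0$ in $L^2$. So $\p_tV-\Delta V$ annihilates $\varphi$. Hence $\p_tV-\Delta V=q(t)\boldsymbol\delta_0$ for some distribution $q$.

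For a multi-index $\beta$, the function $\varphi_\beta=\p_x^\beta(G/\tau)$ solves the backward heat equation. The weighted bound on $V$ allows us to test against it, and we get
\[
\frac d{dt}\int V\varphi_\beta\,dx=q(t)\varphi_\beta(t,0).
\]
Taking $\beta=0$ gives $q=0$. So each $\int V\varphi_\beta\,dx$ is constant in time. Its average over $\tau\in[s,2s]$ is $O(s^{(\gamma-|\beta|)/2})$ as $s\to\infty$, so it vanishes for $|\beta|\ge1$. All Hermite coefficients of $V$ are therefore zero, and $V=0$.

By Lemma \ref{lem:ss}(a), $\na_{t,x}u_n\to0$ locally uniformly off $x=0$. Since $\kappa_nV_n\to0$ in $L^2_\loc$, it follows that $\kappa_nV_n\to0$ locally uniformly there. Multiply \eqref{eq:Veq} by $\varphi^2V_n$, with $\varphi$ a test function supported off $x=0$. The nonlinear term can be absorbed, and we obtain
\begin{equation}\label{eq:strong}
\na V_n\to0\quad\text{in }L^2_\loc\big((-\infty,0)\times(\R^2\setminus\{0\})\big).
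\end{equation}

\textbf{Step 3: no concentration on the line $x=0$.} For $0<r\le1$ let $\psi=|x|^2\chi(x/r)$ and $P_n^r(t)=\int\psi\,e(V_n)$. By \eqref{eq:le} and \eqref{eq:stress},
\[
\frac d{dt}P_n^r=-\int\psi h_n|\p_tV_n|^2+\int\p_i\p_j\psi\,S_{ij}(V_n)+\int(h_n-1)\p_tV_n\cdot(\na\psi\cdot\na V_n).
\]
Since $S$ is trace-free, only $|x|\ge r$ contributes to the middle term. Let $I\subset(-\infty,0)$ be a compact interval. Then \eqref{eq:Vn} and \eqref{eq:strong} give
\[
\limsup_{n\to\infty}\int_I\Big|\frac d{dt}P_n^r\Big|\,dt\le C_Ir^2,\qquad P_n^r-P_n^1\to0\ \text{ in }L^1(I).
\]
As $r$ is arbitrary, a subsequence of $P_n^1$ converges in $L^1_\loc(-\infty,0)$ to a constant $P\ge0$. For small $s$, take $r=\sqrt s$ and use \eqref{eq:Vn}. This gives $P\les s$, so $P=0$. With \eqref{eq:strong} we conclude that, for each fixed $R<\infty$,
\[
\int_{\tau_n}^{2\tau_n}\sigma_R^2\,\frac{d\tau}\tau=o(\kappa_n^2).
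\]
Now integrate \eqref{eq:F} over $[\tau_n,2\tau_n]$ against $d\tau/\tau$. We get $\kappa_n^2\les R^{-2}\kappa_n^2+o(\kappa_n^2)$, which is false for large $R$. This proves \eqref{eq:decay}.

\textbf{Step 4: the moment bound.} Fix $K\ge1$. For small $\tau$ let $\phi=|x|\chi(x/(K\sqrt\tau))$. By \eqref{eq:poh} and \eqref{eq:decay}, $\int\phi^2e(u)\les\tau^{1+\gamma}$ at some time in $[-2\tau,-\tau]$. By \eqref{eq:le},
\[
\frac d{dt}\Big(\int\phi^2e(u)\Big)^{1/2}\les\|\p_tu\|_{L^2(D_{2K\sqrt\tau})}.
\]
The integral of the right side over $[-2\tau,-\tau]$ is $\les\sqrt{\tau F(2\tau)}$. Hence
\begin{equation}\label{eq:mom2}
\int_{D_{K\sqrt\tau}}|x|^2|\na u(-\tau)|^2\le C_K\tau^{1+\gamma}.
\end{equation}
This proves \eqref{eq:moment}. Comparing \eqref{eq:moment} with \eqref{eq:locate} gives the bound on the centers and scales.

\textbf{Step 5: H\"older continuity.} Consider the region $\mathcal U=\{K\sqrt\tau\le|x|\le r_0\}$ with $K\ge1$. By Lemma \ref{lem:ss}(a), $|\na u|\le|x|^{-1}$ on $\mathcal U$ if $r_0$ is small. By the Bochner formula, $w=h^{-1}|\na u|^2$ then satisfies
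\[
(\p_t-h^{-1}\Delta)w\le C(1+w)w\le C_0|x|^{-2}w\quad\text{on }\mathcal U,
\]
with $C_0$ independent of $K$. Let $b=|x|^{2\gamma-2}\big(1-\frac12K^2\tau|x|^{-2}\big)$. On $\mathcal U$ we have $b\simeq|x|^{2\gamma-2}$ and $|\Delta b|\les|x|^{2\gamma-4}$, uniformly in $K$, while $\p_tb=\frac12K^2|x|^{2\gamma-4}$. So $b$ is a supersolution once $K$ is large.

On $|x|=K\sqrt\tau$ we have $w\les b$, by \eqref{eq:mom2} (with a larger $K$) and $\eps$-regularity. The same bound holds on $|x|=r_0$, where $u$ is regular. By the maximum principle, $w\les b$ on $\mathcal U$. Thus $|\na u^*|\les|x|^{\gamma-1}$ near $0$, and $u^*\in C^\gamma$. \qed

\subsection{Proof of Theorem \ref{thm:4}}

Identify $\R^2$ with $\mathbb C$ and write $u=(u',u_3)\in\mathbb C\times\R$. Call $u$ \emph{symmetric} if
\[
u(iz)=(-u'(z),u_3(z)),\qquad u(\bar z)=(\overline{u'(z)},u_3(z)).
\]
By uniqueness, the flow preserves this property. For $p=(a,b)\in\R^2$ near $p_0=(1,1)$, define
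\[
w_p=\frac{az^2}{z^4+b},\qquad\om_p=\frac{(2w_p,1-|w_p|^2)}{1+|w_p|^2},\qquad Z_j=\p_{p_j}\om_p .
\]
Each $\om_p$ is a symmetric bubble of energy $16\pi$. We have $|Z_j|\les\jz^{-2}$ and $|\na\om_p|+|\na Z_j|\les\jz^{-3}$.

If $u=\om+v$ is sphere-valued and $\om=\om_p$, then $2\om\cdot v=-|v|^2$. Hence
\begin{gather}
2(E(u)-16\pi)=\int|\na v|^2-|\na\om|^2|v|^2=:\mathcal Q(v),\qquad\T(u)=\mathcal Lv+\mathcal N(v),\label{eq:exp}\\
\mathcal Lv=\Delta v+|\na\om|^2v+2(\na\om\cdot\na v)\om,\qquad\mathcal N(v)=2(\na\om\cdot\na v)v+|\na v|^2u .\notag
\end{gather}
For $k=1,2$ let $\|v\|_{X^k}=\|\na^kv\|_{L^2}+\|v\|_{L^2(D_1)}$. The first norm is equivalent to that of $H^1(\Sp^2)$. If $v$ is symmetric, then $\na v$ is odd and so has mean zero on circles. The inequalities of Wirtinger, Hardy and Ladyzhenskaya then give
\begin{equation}\label{eq:hardy}
\|\jz^{-1}\na v\|_{L^2}+\|\jz^{-2}v\|_{L^2}\les\min\big(\|v\|_{X^1},\|v\|_{X^2}\big),\qquad\|\mathcal N(v)\|_{L^2}\les\|v\|_{X^1}\|v\|_{X^2}.
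\end{equation}
We determine $p$ from $u$, by the inverse function theorem, through the conditions
\begin{equation}\label{eq:oc}
\int\chi\,v\cdot Z_j(p_0)=0,\qquad j=1,2 .
\end{equation}

\begin{lem}\label{lem:coer}
There is $\beta>0$ with the following property. Let $u=\om_p+v$ be symmetric and sphere-valued, with \eqref{eq:oc} and $|p-p_0|+\|v\|_{X^1}\le\beta$. Then $\|v\|_{X^1}^2\les E(u)-16\pi$. If $\na^2v\in L^2$, then also $\|v\|_{X^2}\les\|\T(u)\|_{L^2}$.
\end{lem}

\begin{proof}
Let $\om=\om_{p_0}$. We first note that a symmetric $V\in H^1(\Sp^2)$ with $V\cdot\om=0$, \eqref{eq:oc} and $\mathcal Q(V)\le0$ must vanish. Indeed, by the Bogomol'nyi identity, $\mathcal Q(V)$ is a positive multiple of $\|\bar\p V\|_{L^2}^2$. So $V$ is a holomorphic section of $\om^*T\Sp^2$. It thus corresponds to a variation $P(z)/(z^4+1)^2$ of $w_{p_0}$, with $P$ a polynomial of degree at most $8$. By symmetry $P=c_1z^2+c_2z^6$ with real coefficients. So $V$ lies in the span of $Z_1$ and $Z_2$, and \eqref{eq:oc} gives $V=0$.

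If the first estimate fails, there are $p_n\to p_0$ and $v_n\to0$ in $X^1$ such that $V_n=v_n/\|v_n\|_{X^1}$ has $\limsup\mathcal Q(V_n)\le0$. A weak limit $V$ is orthogonal to $\om$, because $2\om_{p_n}\cdot V_n=-v_n\cdot V_n$. It satisfies $\mathcal Q(V)\le0$, so $V=0$. By Rellich's theorem $V_n\to0$ in $L^2(\Sp^2)$, and then $\|V_n\|_{X^1}\to0$. This is a contradiction.

If the second estimate fails, normalize in $X^2$ instead. By \eqref{eq:hardy}, $\mathcal LV_n\to0$ in $L^2$, and the lower order terms of $\mathcal LV_n$ subconverge strongly. So $V_n\to V\ne0$ in $X^2$. The limit is symmetric and satisfies $\mathcal LV=0$, $V\cdot\om=0$ and \eqref{eq:oc}. The function $f=\Delta V'$ has $\jz^2f\in L^2$, and $\int f=0$ by symmetry. Hence $\na\Delta^{-1}f\in L^2$. The difference $\na V'-\na\Delta^{-1}f$ is odd and harmonic with gradient in $L^2$, so it vanishes. Since $V_3=-\om'\cdot V'/\om_3$ for large $|z|$, we get $V\in H^1(\Sp^2)$. Testing $\mathcal LV=0$ with $V$ gives $\mathcal Q(V)=0$. So $V=0$, a contradiction.
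\end{proof}

\textbf{Step 1: the data.} Fix a smooth $\vartheta:\R\to[-1,1]$ with $\vartheta(s)=0$ for $s\le0$ and $\vartheta(s)=\sin s$ for $s\ge1$. For $\kappa$ small and $R$ large, let
\[
\psi(r)=\kappa\,\vartheta(\log\log r-\log\log R)\quad(r\ge R),\qquad\psi(r)=0\quad(r\le R).
\]
Put $u_0=\om_{p_0}$ on $D_R$. For $z=re^{i\theta}$ with $r\ge R$, put
\[
u_0'=\om_{p_0}'+\frac{r}{4\pi}\frac{d\psi}{dr}\,e^{-2i\theta},\qquad u_{0,3}=\sqrt{1-|u_0'|^2}.
\]
This map is smooth and symmetric, and it tends to $(0,1)$ at infinity. With $\eps=(\log R)^{-1/2}$, the difference $v_0=u_0-\om_{p_0}$ satisfies \eqref{eq:oc} and $\|v_0\|_{X^1}\les\eps$. By \eqref{eq:exp}, $E(u_0)-16\pi\les\eps^2$.

Let $[0,T)\subset[0,T_+)$ be the maximal interval on which $u(t)=\om_{p(t)}+v(t)$, with \eqref{eq:oc} and $|p-p_0|+\|v\|_{X^1}<\beta$. Write $\mathfrak t(t)=\|\p_tu(t)\|_{L^2}$. Lemma \ref{lem:coer}, \eqref{eq:diss} and the time derivative of \eqref{eq:oc} give
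\begin{equation}\label{eq:boot}
\|v\|_{X^1}\les\eps,\qquad|\dot p|+\|v\|_{X^2}\les\mathfrak t\ \text{ a.e.},\qquad\int_0^T\mathfrak t^2\,dt\les\eps^2 .
\end{equation}

\textbf{Step 2: the effect of the tail.} Let $\mathfrak m(r)=1-(1+r)e^{-r}$ and
\[
Y_s(z)=\Big(\frac2{z^2}\,\mathfrak m\Big(\frac{|z|^2}{4+4s}\Big),0\Big),\qquad s\ge0 .
\]
One checks that $\p_sY_s=\Delta Y_s$ and $|Y_s|\les(1+s+|z|^2)^{-1}$. Since $\p_tv\in L^2_tL^2_x$, we may define $I(t)=\int(v(t)-v_0)\cdot Y_0$. We have
\[
\p_tv-\Delta v=f:=-\dot p_jZ_j+(\mathcal L-\Delta)v+\mathcal N(v).
\]
By \eqref{eq:hardy} and \eqref{eq:boot},
\[
\int|f||Y_s|\,dx\les\mathfrak t\,\frac{\log(2+s)}{1+s}+\mathfrak t^2 .
\]
The factor multiplying $\mathfrak t$ is square integrable in $s$. So Duhamel's formula and Cauchy--Schwarz give $I(t)=\int v_0\cdot(Y_t-Y_0)+O(\eps)$. Since $|r\,d\psi/dr|\les\eps$, we obtain
\begin{equation}\label{eq:I}
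I(t)=\int_0^\infty\frac{d\psi}{dr}\Big[\mathfrak m\Big(\frac{r^2}{4+4t}\Big)-\mathfrak m\Big(\frac{r^2}4\Big)\Big]dr+O(\eps)=-\psi(\sqrt{1+t})+O(\eps).
\end{equation}

\textbf{Step 3: modulation.} We have $\mathcal LZ_j=0$ and $Z_j\cdot\om_p=0$. Integrating by parts,
\[
\int\mathcal Lv\cdot Z_j=-2\int(\na\om_p\cdot\na Z_j)\,\om_p\cdot v=\int(\na\om_p\cdot\na Z_j)|v|^2 .
\]
By \eqref{eq:hardy}, this integral and $\int\mathcal N(v)\cdot Z_j$ are $O(\|v\|_{X^2}^2)$. Hence $\int\p_tu\cdot Z_j=O(\mathfrak t^2)$.

Write $\om_p=(0,1)+aY_0+\Xi_p$. The map $\Xi_p$ and its derivatives in $p$ are $O(\jz^{-4})$. Put $B_j=\int v\cdot\p_{p_j}\Xi_p$, so that $|B|\les\min(\eps,\mathfrak t)$. Let $\Gamma(p)=(\int Z_j\cdot Z_k)_{j,k}$, which is smooth and positive definite. Substituting $\p_tu=\dot p_kZ_k+\p_tv$, we find
\[
\Gamma(p)\dot p+\dot I\,e_1+\dot B=O(\mathfrak t^2).
\]
Decreasing $\beta$ from the outset, choose coordinates $\Theta$ on $|p-p_0|\le\beta$ with $\Theta(p_0)=0$ and $d\Theta(\Gamma^{-1}e_1)=e_1$. Multiply by $d\Theta\,\Gamma^{-1}$ and use $|B||\dot p|\les\mathfrak t^2$. This gives
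\[
\frac d{dt}\big[\Theta(p)+Ie_1+d\Theta\,\Gamma^{-1}B\big]=O(\mathfrak t^2).
\]
By \eqref{eq:boot} and \eqref{eq:I},
\begin{equation}\label{eq:traj}
\Theta(p(t))=\psi(\sqrt{1+t})\,e_1+O(\eps)\qquad(0\le t<T).
\end{equation}
For $\kappa$ and $\eps$ small, we get $|p-p_0|+\|v\|_{X^1}\le\beta/2$, and so $T=T_+$. Since $\|\na v\|_{L^2}\les\eps$, energy cannot concentrate. Thus $T_+=\infty$ by Theorem \ref{thm:struwe}.

\textbf{Step 4: conclusion.} Apply Lemmas \ref{lem:ss}(b) and \ref{lem:comp} at the scale $\sqrt t$. They show that $\lim_{t\to\infty}E(u(t))\in\Lambda$, and $\Lambda\subset4\pi\Z$ for the round sphere. The limit therefore equals $16\pi$, and $\|v(t)\|_{X^1}\to0$ by Lemma \ref{lem:coer}. Choose $t_n^\pm\to\infty$ with $\psi(\sqrt{1+t_n^\pm})=\pm\kappa$ and such that $p(t_n^\pm)$ converges to some $p^\pm$. Then $E(u(t_n^\pm)-\om_{p^\pm})\to0$, and $\Theta(p^\pm)=\pm\kappa e_1+O(\eps)$ by \eqref{eq:traj}.

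Let $\varsigma(p)=a^2/b$. The critical values of $w_p$ are $0$ and $\pm\frac12\sqrt\varsigma$. So the least distance between distinct critical values of $\om_p$ is $2\arctan(\frac12\sqrt\varsigma)$. This number is unchanged by isometries of the target and by conformal diffeomorphisms of the domain. At $p_0$, the derivative of $\varsigma$ along $\Gamma^{-1}e_1$ is $(\Gamma_{12}+2\Gamma_{22})/\det\Gamma$, and
\[
\Gamma_{12}+2\Gamma_{22}=\int(Z_1+2Z_2)\cdot Z_2=4\int\frac{|z|^4(1-\re z^4)}{(|z^4+1|^2+|z|^4)^2}\,dx .
\]
This is positive. Indeed, the rotation $z\mapsto e^{i\pi/4}z$ changes the sign of $\re z^4$, and of two points paired in this way, the one with $\re z^4>0$ has the larger denominator. Fixing $\kappa$ small and then $R$ large, we obtain $\varsigma(p^+)>\varsigma(p^-)$. So $\om^\pm=\om_{p^\pm}$ have the required properties. \qed

\end{document}
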